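\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\oH}{\overline{\mathcal{H}}}
\newcommand{\hh}{\hat{h}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cdef}[1]{\textsf{\textit{#1}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
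\newtheorem{corox}[thmx]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Two-step nilpotency for varieties with a dense set of integral points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal variety over a number field whose integral points are Zariski dense.
We show that every torsion-free nilpotent quotient of the topological fundamental group of $X$ has class at most two, and for smooth quasi-projective $X$ we determine the Malcev Lie algebras that occur.
Together with a theorem of Rogov, this proves the arithmetic form of Campana's nilpotency conjecture for all solvable quotients.
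The main step is a degeneracy theorem for rational points on finite covers of abelian varieties.
\end{abstract}

\subjclass[2020]{14G05 (11G35, 14F35, 14G40)}
\maketitle

\section{\bf Introduction}
This paper concerns the restrictions that a Zariski dense set of integral points places on the fundamental group of a variety.

Campana \cite{Cam04,Cam11} conjectured that the varieties with potentially dense integral points are the special ones, and that special projective manifolds have virtually abelian fundamental group.
For non-projective varieties, one has to replace ``abelian'' by ``nilpotent'' \cite{CDY}. Indeed, a $\Gm$-torsor of non-zero degree over an elliptic curve is special, and its fundamental group is a Heisenberg group.
Nilpotency class two is expected to be the worst that can happen (see \cite{AC,CDHP}).
These expectations combine into the following statement, which does not mention special varieties. We refer to \cite{JR} for the projective case and its analogue over function fields.

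\begin{conj}[Arithmetic form of the nilpotency conjecture]
If a normal $\Qb$-variety $X$ has potentially dense integral points, then $\pi_1(X^{\an})$ has a subgroup of finite index which is nilpotent of class at most two.
\end{conj}

When $X$ is smooth and projective, the nilpotent and solvable quotients of $\pi_1(X^{\an})$ are understood.
By Faltings \cite{Fal91,Fal94}, the Albanese map of $X$ is surjective. By Campana \cite{Cam95}, this forces every torsion-free nilpotent quotient to be abelian. A theorem of Delzant \cite{Del} then takes care of solvable quotients.

This argument breaks down when $X$ is not projective.
Vojta's theorem \cite{Voj96} shows that the quasi-Albanese map is dominant, but dominance no longer bounds the nilpotency class by two.
For instance, blow up the origin in the square of an elliptic curve, and remove the strict transforms of the two axes and the antidiagonal.
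The resulting surface maps birationally to the abelian surface and its image meets every divisor, yet its fundamental group has a torsion-free nilpotent quotient of class three (Example~\ref{exam:three}).
There is a second difficulty.
The quasi-Albanese map may factor through a ramified cover, and ruling this out is an open case of the Lang--Vojta conjecture.

We prove the conjecture for nilpotent and solvable quotients without ruling out such covers.
First, we show that a quotient of class three produces a divisor of a particular kind on a finite cover of an abelian variety.
Second, we show that such a divisor prevents the integral points from being dense.

\subsection*{Statement of topological results}
Our main result bounds the nilpotency class.

\begin{thmx}\label{thmx:A}
Let $X$ be a normal $\Qb$-variety with potentially dense integral points.
Then, every torsion-free nilpotent quotient of $\pi_1(X^{\an})$ has class at most two.
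\end{thmx}

The bound is sharp. In fact, torus torsors account for all the Malcev Lie algebras that occur.

\begin{thmx}\label{thmx:B}
For a complex Lie algebra $\mathfrak{g}$, the following are equivalent:
\begin{enumerate}
\item $\mathfrak{g}$ is the Malcev Lie algebra of a smooth quasi-projective $\Qb$-variety with potentially dense integral points;
\item $\mathfrak{g}$ is the Malcev Lie algebra of a $\Gm^k$-torsor over an abelian $\Qb$-variety, for some $k\geq 0$.
\end{enumerate}
\end{thmx}

Rogov's extension of Delzant's theorem (Theorem~\ref{thm:Rogov}) lets us pass to solvable quotients.

\begin{corox}\label{corox:C}
Let $X$ be a normal $\Qb$-variety with potentially dense integral points.
Then, every virtually solvable quotient of $\pi_1(X^{\an})$ has a subgroup of finite index which is nilpotent of class at most two.
\end{corox}

No linearity is assumed in Corollary~\ref{corox:C}.
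On the other hand, our method says nothing about quotients that are not virtually solvable, and the conjecture for the whole fundamental group remains open.

\subsection*{Statement of Diophantine results}
The arithmetic input is the following theorem, in which the divisor of $u$ need not be effective and the cover may be ramified.

\begin{thmx}\label{thmx:D}
Let $A$ be an abelian variety over a number field $K$, and let $\pi\colon Y\to A$ be a finite surjective morphism from a normal $K$-variety.
Let $L$ be a line bundle on $A$ with an adelic metric, and let $u$ be a non-zero rational section of $\pi^*L$ with $\dv(u)\neq 0$.
Then, for every finite set $S$ of places of $K$, the set
\[
\{y\in Y(K)\setminus \Supp\dv(u) : \|u(y)\|_v=1 \text{ for all } v\notin S\}
\]
is not Zariski dense in $Y$.
\end{thmx}

\subsection*{Related results}
Cadorel--Deng--Yamanoi \cite{CDY} proved that complex linear quotients of $\pi_1(X^{\an})$ are virtually nilpotent when $X$ is special or contains a Zariski dense entire curve.
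Cao--Deng--Hacon--P\u{a}un \cite{CDHP} improved this to class two, and \cite{OAI2} gives an independent proof for special varieties.
A proof of the abelianity conjecture for special compact K\"ahler manifolds appears in \cite{OAI1}.
These theorems do not cover our situation, since a variety with dense integral points is not known to be special or to contain a Zariski dense entire curve.
Aguilar--Campana \cite{AC} treated varieties with proper quasi-Albanese map.
The topological half of our argument is a computation in Morgan's model \cite{Mor}, in the spirit of \cite{Cam95}.

Three cases of Theorem~\ref{thmx:D} follow from earlier work.
If $Y=A$ and $\dv(u)$ is effective, it follows from Faltings' theorem on integral points \cite{Fal91}.
If $L$ is algebraically trivial, it follows from \cite{Voj96}.
For a product of two elliptic curves and the difference of the two axes, it concerns pairs of points with the same denominator. This case is discussed by Corvaja--Zannier \cite{CZ} under Vojta's conjecture, and it follows from the recent bound for greatest common divisors on abelian surfaces in \cite{GCD}.

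Our proof of Theorem~\ref{thmx:D} uses Vojta's method, as developed in \cite{Fal91,Voj96,Rem05}. Products of varying subvarieties appear in this method in work of Dill \cite{Dil}, and Siu's inequality was used for height bounds by Habegger \cite{Hab}.
On a semi-abelian variety one compares a point with a multiple of another point. Here the section $u$ scales quadratically, so when $\pi(y')$ is close to $a\pi(y)$ we compare $u(y')$ with $u(y)^{a^2}$.

\subsection*{Organization}
Section~\ref{sec:conv} fixes our conventions, and Section~\ref{sec:prelim} states the Diophantine results that we quote.
We prove Theorem~\ref{thmx:D} in Section~\ref{sec:dioph}.
In Section~\ref{sec:top}, we deduce Theorem~\ref{thmx:A}, Theorem~\ref{thmx:B}, and Corollary~\ref{corox:C}.

\section{\bf Conventions}\label{sec:conv}

\subsection{Fields}
We regard $\Qb$ as a subfield of $\C$, and $K\subset\Qb$ denotes a number field.
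For a place $v$ of $K$, we write $\C_v$ for the completed algebraic closure of $K_v$.
Sums over places are weighted by $[K_v:\Q_v]/[K:\Q]$, so that the product formula holds.
The symbol $c_v$ denotes a family of non-negative real numbers, almost all zero, which may change from line to line.

\subsection{Algebraic geometry}
Varieties are separated, of finite type, and geometrically integral.
A $\Qb$-variety has \cdef{potentially dense integral points} if it has a model over some ring $\cO_{K,S}$ of $S$-integers whose $\cO_{K,S}$-points are Zariski dense.
This property passes to proper birational modifications and, by the Chevalley--Weil theorem, to connected finite \'etale covers.
A sequence of points is \cdef{generic} if each proper closed subset contains only finitely many of its terms.
We write tensor products of line bundles additively.
For $\Q$-line bundles, $L_1\leq L_2$ means that a positive multiple of $L_2-L_1$ has a non-zero section.

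\subsection{Metrics and heights}
We refer to \cite{BG,YZ} for heights and adelic line bundles.
Two adelic metrics on a line bundle agree at almost all places.
The bundle $\cO(1)$ on projective space carries the metric $\|X_i\|_v=|X_i|_v/\max_j|X_j|_v$, which is nef.
Symmetric rigidified line bundles on abelian varieties carry their canonical metrics, for which the isomorphisms given by the theorem of the cube are isometries.
For a global section $s$ we put
\[
h(s)=\sum_v\log\sup\|s\|_v,
\]
where the suprema are over $\C_v$-points.
We write $\overline{L}(c)$ for $\overline{L}$ with its metrics rescaled by constants so that all heights increase by $c$.
Arithmetic intersection numbers are divided by $[K:\Q]$.

\subsection{Fundamental groups}
The \cdef{Malcev Lie algebra} of a variety $X$ is the Lie algebra of the unipotent completion of $\pi_1(X^{\an})$ over $\C$.

\section{\bf Preliminaries on Diophantine geometry}\label{sec:prelim}
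Here we record four results which will be used without proof.

\subsection{Subvarieties of semi-abelian varieties}

\begin{theorem}[\cite{Voj96}]\label{thm:Vojta}
The Zariski closure of a set of $S$-integral points on a semi-abelian $K$-variety is a finite union of translates of semi-abelian subvarieties.
\end{theorem}

For a closed subvariety $V$ of a semi-abelian variety, let $Z(V)$ be the union of the translates of positive dimensional semi-abelian subvarieties contained in $V$.
It is a proper closed subset of $V$ when $V$ has finite stabilizer \cite{Abr}.

\begin{theorem}[\cite{Rem03}]\label{thm:Remond}
Let $G=A\times\Gm^k$ with $A$ an abelian $\Qb$-variety, and let $h$ be the sum of an ample symmetric N\'eron--Tate height on $A$ and the Weil height on $\Gm^k$.
Let $\Gamma\subset G(\Qb)$ be a subgroup of finite rank, and let $V\subset G$ be a closed subvariety.
Then, there is $\varepsilon>0$ such that $h$ is bounded on the set of points of $V\setminus Z(V)$ of the form $\gamma+z$ with $\gamma\in\Gamma$ and $h(z)\leq\varepsilon(1+h(\gamma))$.
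\end{theorem}

\subsection{Small sections and the product theorem}
We construct auxiliary sections with Yuan's arithmetic version of Siu's inequality.

\begin{theorem}[\cite{Yua,YZ}]\label{thm:Yuan}
Let $\overline{L}_1,\overline{L}_2$ be nef adelic $\Q$-line bundles on a projective $K$-variety of dimension $n$.
If $\overline{L}_1^{\,n+1}>(n+1)\overline{L}_1^{\,n}\cdot\overline{L}_2$, then some positive multiple of $\overline{L}_1-\overline{L}_2$ has a non-zero section $s$ with $h(s)\leq 0$.
\end{theorem}

Let $F$ be a non-zero form of multidegree $(d_0,\dots,d_r)$ on $(\PP^r)^{r+1}$.
The \cdef{index} of $F$ at a point is the least value of $\sum_i|k_i|/d_i$ over the multi-indices $(k_0,\dots,k_r)$ of the non-zero Taylor coefficients of $F$ at that point.
The \cdef{height} $\operatorname{ht}(F)$ is the projective height of the vector of coefficients. Cauchy's inequality gives $\operatorname{ht}(F)\leq h(F)$.
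We use the following consequence of Faltings' arithmetic product theorem.

\begin{theorem}[\cite{Fal91,Eve}]\label{thm:product}
For $r\geq1$ and $\varepsilon>0$, there is a constant $c$ with the following property.
Suppose that $d_i/d_{i+1}\geq c$ for all $i<r$ and that $F$, defined over $\Qb$, has index at least $\varepsilon$ at $(p_0,\dots,p_r)$.
Then, for some $i$, there is a non-zero form $G$ on $\PP^r_{\Qb}$ such that
\[
G(p_i)=0,\qquad \deg G\leq c,\qquad d_i\operatorname{ht}(G)\leq c\,(d_0+\operatorname{ht}(F)).
\]
\end{theorem}

\section{\bf Rational points on covers of abelian varieties}\label{sec:dioph}
This section contains the proof of Theorem~\ref{thmx:D}.
Throughout, we suppose that the set in that theorem is Zariski dense, and we seek a contradiction.
We are free to enlarge $K$ and $S$, to change the metric, and to replace $u$ by a power.

\subsection{Reductions}

\begin{lemma}\label{lem:reduce}
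We may assume that $L$ is symmetric and that $Z=\pi(\Supp\dv(u))$ has finite stabilizer in $A$, provided that we only require $\pi(Y)$ to be a translate of an abelian subvariety $A_0\subseteq A$.
\end{lemma}

\begin{proof}
Take a counterexample with $\dim A$ minimal, and let $q\colon A\to A'$ be the quotient by the identity component of the stabilizer of $Z$.
Write $Z=q^{-1}(Z')$ and $d=\deg\pi$.
The norm of $u$ is a rational section of $dL$ whose divisor is supported on $q^{-1}(Z')$. As $q$ is smooth with connected fibers, this divisor is a pullback, so $dL\cong q^*L'$ for some line bundle $L'$ on $A'$.

Let $Y\to Y'\to A'$ be the Stein factorization of $q\circ\pi$.
The section $u^d$ has no zeros or poles over $A'\setminus Z'$, and hence it is the pullback of a rational section $u'$ on $Y'$.
We have $\dv(u')\neq0$, and the images of our points make $(Y',A',L',u')$ a counterexample.
By minimality, the stabilizer of $Z$ is finite.

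Next, write $2L=L_+ + L_-$ with $L_+$ symmetric and $L_-\in A^\vee(K)$.
Embed $A$ in $A\times A^\vee$ as $A\times\{L_-\}$.
The sum of the pullback of $L_+$ and the Poincar\'e bundle is symmetric and restricts to $2L$. We replace $A$ by $A\times A^\vee$, $L$ by this sum, and $u$ by $u^2$.
\end{proof}

Fix a symmetric very ample line bundle $H$ on $A$ such that $H+L$ and $H-L$ are ample, and let $\hh$ be its N\'eron--Tate height.
Give $H$ and $L$ their canonical metrics, and enlarge $K$ so that all abelian subvarieties of $A$ are defined over $K$.
On each quotient $A/B$, fix an ample symmetric N\'eron--Tate height $\hh_{A/B}$.

Choose a generic sequence $(z_j)$ in our dense set, and put $Q_j=\pi(z_j)$.
Then $\hh(Q_j)\to\infty$, and $\log\|u(z_j)\|_v=O(\hh(Q_j))$ by Liouville's inequality.
By the Mordell--Weil theorem, we may pass to a subsequence for which
\begin{equation}\label{eq:converge}
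\frac{Q_j}{\hh(Q_j)^{1/2}}\in A(K)\otimes\mathbb{R}
\quad\text{and}\quad
\frac{\log\|u(z_j)\|_v}{\hh(Q_j)}\quad(v\in S)
\quad\text{converge.}
\end{equation}

Let $B\subseteq A$ be an abelian subvariety of least dimension such that $\hh_{A/B}(Q_j)=o(\hh(Q_j))$ along some subsequence, and pass to that subsequence.
If $B'$ has the same property along a further subsequence, then so does $(B\cap B')^0$. Therefore,
\begin{equation}\label{eq:minimal}
\liminf_{j\to\infty}\hh_{A/B'}(Q_j)/\hh(Q_j)>0\quad\text{whenever } B\not\subseteq B'.
\end{equation}
In particular, $B\subseteq A_0$. Put $r=\dim B$, and note that $r\geq1$.
Let $g\colon Y\to W$ be the Stein factorization of $Y\to A/B$, and write $Y_w$ for its fibers.

\begin{lemma}\label{lem:fibers}
There are a dense affine open $W^\circ\subseteq W$ and sections $x_0,\dots,x_r\in H^0(A,H)$ such that the following hold for $w\in W^\circ$.
\begin{enumerate}
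\item The fiber $Y_w$ is a normal variety, and $\pi(Y_w)$ is a coset of $B$.
\item The image of $\Supp\dv(u|_{Y_w})$ is an ample divisor on this coset.
\item The map $p=[x_0:\dots:x_r]\colon Y_w\to\PP^r$ is a finite surjective morphism whose degree does not depend on $w$, and $x_0$ does not vanish identically on $Y_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds for general $w$ because $Y$ is normal, the characteristic is zero, and $B\subseteq A_0$.
For (3), choose $r+1$ sections with no common zero on one general fiber, and shrink $W^\circ$.

It suffices to prove (2) for the geometric generic fiber.
Let $B_1\subseteq B$ be the identity component of the stabilizer of the divisor in question. Like every abelian subvariety of $B$, it is defined over $K$.
Let $F$ be a component of $\dv(u)$.
If $F$ dominates $W$, then $B_1$ stabilizes the image of its generic fiber, and so it stabilizes $\pi(F)$.
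If not, then the fibers of $F$ over $g(F)$ have dimension $r$, and $\pi(F)$ is stable under all of $B$.
Thus $B_1$ stabilizes $Z$, so $B_1=0$. An effective divisor with finite stabilizer on an abelian variety is ample.
\end{proof}

On $Y_w$, the bundle $\pi^*H=p^*\cO(1)$ now has two metrics.
The common zeros of the $x_k$ on $Y$ lie over $W\setminus W^\circ$, and $W$ is finite over $A/B$.
Hence, by functoriality of Weil functions, for $y\in Y(K)$ with $w=g(y)\in W^\circ$ we have
\begin{equation}\label{eq:twometrics}
\sum_v\ \sup_{Y_w(\C_v)}\left|\log\frac{\|\cdot\|_{\pi^*H,v}}{\|\cdot\|_{p^*\cO(1),v}}\right|\ll 1+\hh_{A/B}(\pi(y)).
\end{equation}

Our choice of $B$ also keeps the points $p(z_j)$ off hypersurfaces of small height.

\begin{lemma}\label{lem:generic}
There is no subsequence along which $G_j(p(z_j))=0$ for non-zero forms $G_j$ over $\Qb$ of bounded degree and height $o(\hh(Q_j))$.
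\end{lemma}

\begin{proof}
Suppose that there is one.
We may assume that all the $G_j$ involve the same monomials and that one of their coefficients is $1$.
The coefficients then form a point $f_j$ of a fixed torus $T$, of height $o(\hh(Q_j))$.
Passing to a subsequence again, we may assume that $(Q_j,f_j)$ is generic in a closed subvariety $V\subseteq A\times T$.

The identity component of the stabilizer of $V$ is a product $B'\times T'$.
Apply Theorem~\ref{thm:Remond} to $V/(B'\times T')$, with $\Gamma$ the image of $A(K)\times\{1\}$.
If $B\not\subseteq B'$, then \eqref{eq:minimal} shows that the images of the points $(Q_j,f_j)$ eventually satisfy the condition of that theorem and have unbounded height, which is impossible.
So $B\subseteq B'$.
The condition that the form with coefficients $f$ vanishes at $(x_0(Q),\dots,x_r(Q))$ is closed in $(Q,f)$, so it holds on $V$.
It follows that $G_j(x_0,\dots,x_r)$ vanishes on $Q_j+B$, contrary to Lemma~\ref{lem:fibers}.(3).
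\end{proof}

Finally, put $\xi=(x_1/x_0,\dots,x_r/x_0)$.
Fix a dense affine open $U\subseteq g^{-1}(W^\circ)$ on which $u$ and $x_0$ are invertible and on which $(g,\xi)\colon U\to W^\circ\times\mathbb{A}^r$ is standard \'etale. We may assume that all $z_j$ lie in $U$.
We also fix $\ell\geq1$ and a section $e\in H^0(Y,\ell\pi^*H)$ such that $eu$ and $e/u$ are regular, and we shrink $U$ so that $e$ is invertible on it.

\subsection{The auxiliary line bundle}
Let $N$ be a positive integer, to be chosen later.
Choose terms $y_0,\dots,y_r$ of the sequence $(z_j)$, and write $P_i=\pi(y_i)$ and $h_i=\hh(P_i)$.
We let $\by=(y_0,\dots,y_r)$ vary in such a way that $h_0$ and all the ratios $h_{i+1}/h_i$ tend to infinity. The notation $o(\cdot)$ refers to this limit, with $N$ fixed.

Put $a_0=1$, and for $i\geq1$ let $a_i$ be a multiple of $N$ nearest to $(h_i/h_0)^{1/2}$.
Then $h_i=(1+o(1))a_i^2h_0$. By \eqref{eq:converge} and the hypothesis at the places outside $S$,
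\begin{equation}\label{eq:close}
\hh(P_i-a_iP_0)=o(a_i^2h_0),\qquad
\sum_v\left|\log\|u(y_i)\|_v-a_i^2\log\|u(y_0)\|_v\right|=o(a_i^2h_0).
\end{equation}
By the choice of $B$, we also have
\[
\kappa:=1+\sum_{i=0}^r a_i^{-2}\,\hh_{A/B}(P_i)=o(h_0).
\]
In what follows, $C$ and $c_v$ may depend on $N$ but not on $\by$. The constants $C_0$, $C_1$ and $\eta$ depend on neither.

Let $\mathcal{P}$ be the line bundle on $A^2$ with fiber $L(t+q)-L(t)-L(q)$ at $(t,q)$. In the same notation, put
\[
m=2(N^2+1),\qquad \Lambda=L(t)+N\mathcal{P},\qquad \cN=mH(t)+4H(q),\qquad \cN'=\cN-2\Lambda.
\]
The identity
\[
2\left(N^2H(t)+H(q)-N\mathcal{P}\right)=(H-L)(Nt+q)+(H+L)(Nt-q)
\]
shows that $\cN'$, like $\cN$, is twice an ample line bundle.
Both are therefore globally generated. Fix bases $(\sigma_\alpha)$ and $(\sigma'_\beta)$ of their spaces of sections.

Let $Y_i=Y_{g(y_i)}$, and let $\pi_i$, $u_i$ and $H_i$ denote the pullbacks of $\pi$, $u$ and $\pi^*H$ from the factor $Y_i$ to $Y_0\times\dots\times Y_r$.
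For $1\leq i\leq r$, define
\[
t_i=\pi_i-a_i\pi_0,\qquad f_i=\left(t_i,\ \tfrac{a_i}{N}\pi_0\right),\qquad w_i=\left(u_i/u_0^{a_i^2}\right)^2.
\]
The theorem of the cube gives an isometry $f_i^*\Lambda\cong\pi_i^*L-a_i^2\pi_0^*L$.
Thus $w_i$ is a rational section of $2f_i^*\Lambda$, and we obtain a rational map to projective space
\[
\psi_i=\left[\,(f_i^*\sigma_\alpha)_\alpha:(w_i\,f_i^*\sigma'_\beta)_\beta\,\right],
\]
whose coordinates are rational sections of $f_i^*\cN$.

Let $\cY$ be the normalization of the closure of the graph of $(\psi_1,\dots,\psi_r)$.
It has dimension $n=r^2+r$, and it maps isomorphically to $\prod Y_i$ wherever all the $\psi_i$ are regular, in particular over $\prod(U\cap Y_i)$.
On $\cY$ we consider the nef $\Q$-line bundles
\[
\cM=\sum_{i=1}^r a_i^{-2}\psi_i^*\cO(1),\qquad
\cT=\sum_{i=1}^r a_i^{-2}t_i^*H,\qquad
\cH=\sum_{i=0}^r a_i^{-2}H_i .
\]
Pulling back the metric on $\cO(1)$ by the $\psi_i$ and by $p$ gives nef adelic $\Q$-line bundles $\oM$ and $\oH$.

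\begin{lemma}\label{lem:heights}
We have $h_{\oM}(\by)\leq(4r/N^2+o(1))h_0$ and $h_{\oH}(\by)\geq(1-o(1))h_0$.
\end{lemma}

\begin{proof}
The sections $\sigma_\alpha$ and $\sigma'_\beta$ have norm at most $e^{c_v}$, so
\[
h(\psi_i(\by))\leq m\,\hh(P_i-a_iP_0)+4(a_i/N)^2h_0+\sum_v\log^+\|w_i(\by)\|_v+C.
\]
The first claim now follows from \eqref{eq:close}. The second follows from $h_{\oH}(\by)\geq h(p(y_0))$ and \eqref{eq:twometrics}.
\end{proof}

\begin{lemma}\label{lem:compare}
\leavevmode
\begin{enumerate}
\item We have $m\cT\leq\cM\leq m\cT+C_0\cH$ and $\cT\leq C_0\cH$.
\item There is an integer $b>1$, independent of $\by$, such that for all sufficiently divisible $D$ the bundle $D(b\oH-\oM)$ has a non-zero section $\gamma$ with $h(\gamma)\leq CD\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of $\psi_i$ generate $\psi_i^*\cO(1)$, and the $f_i^*\sigma_\alpha$ generate $f_i^*\cN$. Hence $mt_i^*H\leq f_i^*\cN\leq\psi_i^*\cO(1)$.
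Let $e_i$ be the pullback of $e$ from $Y_i$. All the coordinates become regular after multiplication by $e_0^{2a_i^2}e_i^2$, so
\[
\psi_i^*\cO(1)\leq mt_i^*H+4(a_i/N)^2H_0+2\ell(a_i^2H_0+H_i).
\]
Put $t_i^+=\pi_i+a_i\pi_0$. There is an isometry $t_i^*H+(t_i^+)^*H\cong2(a_i^2H_0+H_i)$. These relations give (1).

For (2), choose $\tau$ in a fixed basis of $H^0(A,H)$ with $(t_i^+)^*\tau\neq0$.
Multiply the coordinates of $\psi_i$ by
\[
e_0^{2a_i^2}\,e_i^2\,\left((t_i^+)^*\tau\right)^m\,(\pi_0^*x_0)^{4a_i^2-4(a_i/N)^2}\,(\pi_i^*x_0)^4 .
\]
This yields regular sections of $b'(a_i^2H_0+H_i)$, where $b'=2m+2\ell+4$, whose canonical norms are at most $\exp(c_va_i^2)$.
Equivalently, we have a non-zero map $\psi_i^*\cO(1)\to b'(a_i^2H_0+H_i)$ whose norm satisfies the same bound.
Raise this map to the power $D/a_i^2$, take the product over $i$, and multiply by powers of the $\pi_i^*x_0$ to land in $Db\cH$, where $b=rb'$.
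By \eqref{eq:twometrics}, changing from the canonical metrics to the metric of $\oH$ costs at most $CD\kappa$.
\end{proof}

The next proposition is where we use the divisor of $u$. It is essential that $C_1$ does not depend on $N$.

\begin{prop}\label{prop:intersection}
We have $\cM^{n-1}\cdot\cH\leq C_1\cM^n$ and $0<\cH^n\leq C_1\cM^n$.
\end{prop}

\begin{proof}
Put $\Delta=\prod_{i=1}^r a_i^{-2r}$.
By Lemma~\ref{lem:fibers}.(3), $\cH^n$ is a fixed positive multiple of $\Delta$.
Each $t_i$ takes values in a coset of $B$, so $\cT$ is pulled back from a variety of dimension $r^2$.
Intersection numbers of nef classes are monotone for $\leq$, and so Lemma~\ref{lem:compare}.(1) gives
\[
\cM^{n-1}\cdot\cH\leq(m\cT+C_0\cH)^{n-1}\cdot\cH\leq (2C_0)^{n-1}m^{r^2}\cH^n .
\]
It remains to show that $\cM^n\geq m^{r^2}\Delta$. Since $\cM^n\geq m^{r^2}\cT^{r^2}\cdot\cM^r$, it is enough to prove
\begin{equation}\label{eq:count}
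\prod_{i=1}^r(t_i^*H)^r\cdot\prod_{i=1}^r\psi_i^*\cO(1)\geq\prod_{i=1}^r a_i^2 .
\end{equation}

Identify each coset $\pi(Y_i)$ with $B$ by a translation.
By Lemma~\ref{lem:fibers}.(2), there are components $F_i$ of $\dv(u|_{Y_i})$, for $1\leq i\leq r$, whose images $Z_i$ satisfy $Z_1\cdots Z_r\geq1$.
Consider the map
\[
\pi(Y_0)\times Z_1\times\dots\times Z_r\longrightarrow\prod_{i=1}^r t_i(\cY),\qquad (R_0,\dots,R_r)\longmapsto(R_i-a_iR_0)_i
\]
between irreducible varieties of dimension $r^2$.
Its fiber over a general point $(q_1,\dots,q_r)$ is an intersection of general translates of the divisors $[a_i]^{-1}Z_i$.
By Kleiman's transversality theorem, this fiber consists of $(Z_1\cdots Z_r)\prod a_i^2$ distinct points. Moreover, it avoids any prescribed proper closed subset of the source.

We may therefore lift each of these points to a point of $Y_0\times F_1\times\dots\times F_r$ near which $u_0$ is invertible and, for each $i\geq 1$, one of $u_i^{\pm1}$ is regular and vanishes exactly along the preimage of $F_i$.
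All the $\psi_i$ are regular at the lifted points.
If $u$ vanishes along $F_i$, take the section of $\psi_i^*\cO(1)$ given by a general combination of the $w_if_i^*\sigma'_\beta$. If $u$ has a pole along $F_i$, take a general combination of the $f_i^*\sigma_\alpha$.
In both cases, the zero set of this section agrees with the preimage of $F_i$ near the lifted points.

For each $i$, also choose $r$ members of $|H|$ which cut out a finite subset of $t_i(\cY)$ containing $q_i$.
We now have $n$ divisors on $\cY$, and the lifted points are isolated in their intersection.
These divisors belong to base point free linear systems, so the number of isolated points is at most their intersection number \cite[Section 12.2]{Ful}. This proves \eqref{eq:count}.
\end{proof}

Fix a rational number $0<\eta<1$ with $2n\eta C_1\leq1$.

\begin{corollary}\label{cor:small}
For some sufficiently divisible $D>0$, the bundle $D(\oM-\eta\oH)$ has a non-zero section $s$ with $h(s)\leq CD\kappa$.
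\end{corollary}

\begin{proof}
The bundle $\oH$ is pulled back from $(\PP^r)^{r+1}$. There, squaring the coordinates has degree $2^n$ and doubles the metrized bundle. Hence $\oH^{n+1}=0$.
Monotonicity of arithmetic intersection numbers of nef bundles, Lemma~\ref{lem:compare}.(2), and Proposition~\ref{prop:intersection} give
\[
\oM^n\cdot\oH\leq\left((b\oH)(C\kappa)\right)^n\cdot\oH\leq C\kappa\,\cM^n .
\]
Since $\oM^{n+1}\geq0$, for $c\geq0$ we obtain
\[
\oM(c)^{n+1}-(n+1)\eta\,\oM(c)^n\cdot\oH
\geq(n+1)\left(c\left(\cM^n-n\eta\,\cM^{n-1}\cdot\cH\right)-C\kappa\,\cM^n\right).
\]
The right side is at least $(n+1)(c/2-C\kappa)\cM^n$. Take $c=3C\kappa$ and apply Theorem~\ref{thm:Yuan}.
\end{proof}

\subsection{Derivatives of the small section}
The functions $\xi$ on the $r+1$ factors are \'etale coordinates on $\cY$ at $\by$.
Expand $s$ in these coordinates, using a local frame defined over $K$.
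Among the multi-indices of non-zero Taylor coefficients, choose $k=(k_0,\dots,k_r)$ for which
\[
\iota=\frac1D\sum_{i=0}^r a_i^2|k_i|
\]
is least. We first bound $\iota$ from above.

\begin{lemma}\label{lem:index}
We have $\iota=o(1)$.
\end{lemma}

\begin{proof}
Let $\delta$ be the degree of $\cY\to(\PP^r)^{r+1}$, which does not depend on $\by$, and let $F$ be the norm of the section $s\gamma$ of $D(b-\eta)\cH$.
This is a non-zero form of multidegree $d_i=\delta D(b-\eta)/a_i^2$, and $\operatorname{ht}(F)\leq\delta h(s\gamma)\leq CD\kappa$.
Near $\by$, the pullback of $F$ is divisible by $s$. So $F$ has index at least $\iota/(\delta b)$ at $(p(y_0),\dots,p(y_r))$.

Suppose that $\iota$ stays bounded away from zero along a sequence of tuples.
As $d_i/d_{i+1}\to\infty$, Theorem~\ref{thm:product} gives an index $i$ and a non-zero form $G$ of bounded degree which vanishes at $p(y_i)$, with $\operatorname{ht}(G)\ll a_i^2\kappa=o(h_i)$.
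This contradicts Lemma~\ref{lem:generic}.
\end{proof}

To estimate the $k$-th Taylor coefficient, we need polydiscs whose radii do not depend on the $a_i$.
We begin by fixing a neighborhood $\Omega_v$ of $0$ in $A(\C_v)$ for each $v$.
For archimedean $v$, let $\Omega_v$ be the image of a ball on which the exponential map is injective.
For finite $v$, let $\Omega_v$ be a ball in the formal group, and hence a subgroup, with the following property: if $\sigma_\alpha$ has the largest norm among the basis sections of $\cN$ at $z\in A^2(\C_v)$, then the same holds on $z+\Omega_v^2$.
Any small enough ball will do, by uniform continuity. For almost all $v$, the $\sigma_\alpha$ generate $\cN$ on an abelian scheme model, and we take $\Omega_v$ to be the kernel of reduction.

\begin{lemma}\label{lem:charts}
For $y\in U(K)$, there are radii $0<\rho_v\leq1$, almost all equal to $1$, with $\sum_v\log(1/\rho_v)\leq C(1+\hh(\pi(y)))$ and with the following property.
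The local inverse at $y$ of $\xi\colon U\cap Y_{g(y)}\to\mathbb{A}^r$ converges on the open polydisc of radius $\rho_v$ about $\xi(y)$, and every point $y'$ of its image satisfies
\[
y'\in U,\qquad \pi(y')-\pi(y)\in\Omega_v,\qquad \bigl|\log\|u(y')\|_v-\log\|u(y)\|_v\bigr|\leq c_v .
\]
\end{lemma}

\begin{proof}
Embed $U$ as a closed subvariety of an affine space, and put $\nu_v=\log\max(1,|y|_v)$. As $\pi$ is finite, $\sum_v\nu_v\leq C(1+\hh(\pi(y)))$.
Call a number \emph{controlled} if it is at most $\exp(C\nu_v+c_v)$.
The value at $y$ of a fixed regular function on $U$ is controlled, and so is its Lipschitz constant on the unit ball about $y$.

Since $U$ is standard \'etale, it is a principal open subset of a hypersurface $R(w,\xi,\tau)=0$ on which $\partial R/\partial\tau$ is invertible.
Newton's iteration therefore converges, with controlled values, on a polydisc whose inverse radius is controlled (cf.\ \cite[Section 11.4]{BG}).
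By Schwarz's lemma, shrinking the radius by a controlled factor makes $|y'-y|_v$ smaller than the inverse of any prescribed controlled number.

The morphism $(y,y')\mapsto\pi(y')-\pi(y)$ sends the diagonal to $0$, so the distance from its value to $0$ is at most a controlled multiple of $|y'-y|_v$. This gives the second condition.
Up to an error $c_v$, the function $\log\|u\|_v$ is a difference of two functions of the form $\log\max_j|\phi_j|_v$, where the $\phi_j$ are fixed regular functions on $U$ without common zero. To see this, write $L=(L+lH)-lH$ with both terms very ample, and trivialize them by $ux_0^l$ and $x_0^l$.
By the Nullstellensatz, $1/\max_j|\phi_j(y)|_v$ is controlled. This gives the third condition.
\end{proof}

\begin{prop}\label{prop:liouville}
We have $\eta\,h_{\oH}(\by)\leq h_{\oM}(\by)+C\kappa+C\iota h_0$.
\end{prop}

\begin{proof}
Let $\rho_{i,v}$ be the radii attached to $y_i$ by Lemma~\ref{lem:charts}, and let $\mathbb{D}_v\subset\cY(\C_v)$ be the product of the corresponding polydiscs.
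We claim that $f_i^*\cN$ has an analytic frame $\epsilon$ on $\mathbb{D}_v$ with $\bigl|\log\|\epsilon\|_v\bigr|\leq c_va_i^2$.

If $v$ is finite, then $\Omega_v$ is a group, so $f_i(\mathbb{D}_v)\subseteq f_i(\by)+\Omega_v^2$. We take $\epsilon=f_i^*\sigma_\alpha$, where $\sigma_\alpha$ has the largest norm at $f_i(\by)$.
If $v$ is archimedean, then $f_i=f_i(\by)+\exp(\zeta)$ on $\mathbb{D}_v$, with $\zeta$ holomorphic and $|\zeta|\leq Ca_i$.
The canonical metric has translation invariant curvature, so the pullback of $\cN$ by $\zeta\mapsto f_i(\by)+\exp(\zeta)$ has a holomorphic frame whose logarithmic norm is a fixed Hermitian form in $\zeta$. This proves the claim.

Divide the coordinates of $\psi_i$ by $\epsilon$. The logarithm of the largest of them is $\log^+\|w_i\|_v$, up to an error $c_va_i^2$.
By Lemma~\ref{lem:charts}, $\log\|w_i\|_v$ varies by at most $c_va_i^2$ on $\mathbb{D}_v$.
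So $\psi_i^*\cO(1)$ has a frame whose logarithmic norm varies by at most $c_va_i^2$.
The logarithmic norm of the frame $x_0$ of $p^*\cO(1)$ varies by at most $c_v$.
Taking the weights $a_i^{-2}$ into account, we get a frame of $D(\oM-\eta\oH)$ on $\mathbb{D}_v$ whose logarithmic norm varies by at most $c_vD$.

By the minimality of $k$, the $k$-th Taylor coefficient of $s$ defines a non-zero $K$-rational vector $s_k$ in the fiber of $D(\cM-\eta\cH)$ at $\by$, independently of the frame.
Cauchy's inequality in the frame just constructed gives
\[
\log\|s_k\|_v\leq\log\sup\|s\|_v+c_vD+\sum_{i=0}^r|k_i|\log(1/\rho_{i,v}).
\]
Sum over $v$. By the product formula, the left side becomes $D(\eta h_{\oH}(\by)-h_{\oM}(\by))$.
By Corollary~\ref{cor:small} and Lemma~\ref{lem:charts}, the right side is at most $CD\kappa+C\sum_i|k_i|(1+h_i)$.
Finally, $1+h_i\leq2a_i^2h_0$ for all tuples far enough along in our limit.
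\end{proof}

\subsection{Proof of Theorem~\ref{thmx:D}}
The constant $\eta$ does not depend on $N$, so we may fix $N$ with $4r/N^2<\eta$.
Combining Proposition~\ref{prop:liouville} with Lemma~\ref{lem:heights}, Lemma~\ref{lem:index}, and $\kappa=o(h_0)$, we find
\[
\eta\,h_0\leq\left(4r/N^2+o(1)\right)h_0 .
\]
This is absurd, and Theorem~\ref{thmx:D} follows.\qed

\section{\bf Nilpotent and solvable quotients of the fundamental group}\label{sec:top}
We now prove our topological results.
Until further notice, $X$ is a smooth quasi-projective $\Qb$-variety, and $\overline{X}$ is a smooth projective compactification whose boundary is a simple normal crossings divisor with components $D_i$.
Let $a\colon\overline{X}\to A$ be the Albanese map and $X\to G$ the quasi-Albanese map. Recall that $G$ is a semi-abelian variety with abelian quotient $A$, and that $H^1(G)\cong H^1(X)$.
Cohomology has complex coefficients unless we indicate otherwise.

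\subsection{A criterion for two-step nilpotency}
Write $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=\overline{X}$.
The \cdef{Gysin algebra} of $X$ is
\[
\cA=\bigoplus_{p,I}H^p(D_I)\,e_I ,
\]
where $H^p(D_I)e_I$ has degree $p+|I|$ and weight $p+2|I|$.
Multiplication is given by restriction and cup product, with the $e_i$ anticommuting. The differential is an alternating sum of Gysin maps. It preserves weights and satisfies $de_i=[D_i]$.

\begin{theorem}[\cite{Deligne,Mor,Sul}]\label{thm:Morgan}
The cohomology of $\cA$ is isomorphic, as a bigraded algebra, to $\operatorname{gr}^WH^*(X)$.
Moreover, let $\mathfrak{g}$ be a finite dimensional nilpotent Lie algebra. If there is a morphism of differential graded algebras from the Chevalley--Eilenberg algebra $\bigwedge\mathfrak{g}^\vee$ to $\cA$ which is bijective on $H^1$ and injective on $H^2$, then $\mathfrak{g}$ is the Malcev Lie algebra of $X$.
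\end{theorem}

Suppose that $X\to G$ is dominant, and put $V=H^1(\overline{X})$.
Then $a$ is surjective, so $H^*(A)=\bigwedge V$ injects into $H^*(\overline{X})$.
Define
\[
R=\left\{\textstyle\sum_i\lambda_iD_i:\ \lambda_i\in\C,\ \sum_i\lambda_i[D_i]\in\bigwedge^2V\right\}.
\]
This space is defined over $\Q$.
We call a divisor \cdef{vertical} if none of its components dominates $A$.

Let $\cC=\bigwedge(V\oplus R)$, with $V$ in degree $1$ and weight $1$, and $R$ in degree $1$ and weight $2$. Its differential is zero on $V$ and is the class map $R\to\bigwedge^2V$ on $R$.
Thus $\cC$ is the Chevalley--Eilenberg algebra of a nilpotent Lie algebra of class at most two.
Sending $\sum\lambda_iD_i$ to $\sum\lambda_ie_i$ defines a morphism $\varphi\colon\cC\to\cA$ which preserves weights.

\begin{prop}\label{prop:criterion}
Suppose that $X\to G$ is dominant and that $R$ contains no non-zero vertical divisor with rational coefficients.
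Then, $\varphi$ is bijective on $H^1$ and injective on $H^2$.
\end{prop}

\begin{proof}
Both algebras have $H^1=V\oplus R_0$, where $R_0$ is the kernel of the class map. We treat $H^2$ one weight at a time.

\smallskip\noindent
\textit{Weight 2}.
The map is $\bigwedge^2V/dR\to H^2(\overline{X})/\langle[D_i]\rangle$, which is injective by the definition of $R$.

\smallskip\noindent
\textit{Weight 3}.
There are no coboundaries of degree $2$ and weight $3$ in $\cA$, so it suffices to show that
\[
V\otimes R\to\bigoplus_iH^1(D_i),\qquad\sum_i\alpha_i\otimes D_i\mapsto(\alpha_i|_{D_i})_i
\]
is injective.
This map is defined over $\Q$. Let $\sum\alpha_i\otimes D_i$ be a rational element of its kernel.
If $D_i$ dominates $A$, then $V\to H^1(D_i)$ is injective, so $\alpha_i=0$.
Hence, for every rational linear form $\lambda$ on $V$, the divisor $\sum\lambda(\alpha_i)D_i\in R$ is vertical, and so it is zero. Thus every $\alpha_i$ vanishes.

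\smallskip\noindent
\textit{Weight 4}.
The kernel of $d\colon\bigwedge^2R\to\bigwedge^2V\otimes R$ is $\bigwedge^2R_0=\operatorname{gr}^W_4H^2(G)$. We must show that it injects into $\operatorname{gr}_4^WH^2(X)$.
Let $J$ be the kernel of $H^2(G)\to H^2(X)$, which is a mixed Hodge structure.
The space $F^2H^2(G)$ consists of the invariant $2$-forms on $G$.
By dominance, a non-zero invariant form pulls back to a non-zero logarithmic form, and such a form has non-zero cohomology class \cite{Deligne}.
Hence $F^2J=0$. Since $\operatorname{gr}^W_4J$ is of type $(2,2)$, it vanishes, and we conclude by the exactness of $\operatorname{gr}^W$.
\end{proof}

The hypothesis on vertical divisors cannot be dropped.

\begin{example}\label{exam:three}
Let $E$ be an elliptic curve, let $\ell_1,\ell_2\colon E^2\to E$ be the projections, and put $\ell_3=-\ell_1-\ell_2$.
Let $\overline{X}$ be the blow-up of $E^2$ at the origin, let $D_i$ be the strict transform of $\ker\ell_i$, and let $X=\overline{X}\setminus\bigcup D_i$.
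Then $R=\{\sum\lambda_iD_i:\sum\lambda_i=0\}$, $R_0=0$, and $G=E^2$. The algebra $\cC$ is the second stage of the $1$-minimal model of $X$.

For $0\neq\omega\in H^1(E)$, the element $\sum\ell_i^*\omega\otimes D_i$ lies in $V\otimes R$ and is killed by $\varphi$. It is closed, because $\varphi$ is injective on $\bigwedge^3V$, and it is not exact.
So the $1$-minimal model has a non-trivial third stage, and $\pi_1(X^{\an})$ has a torsion-free nilpotent quotient of class three.
By Theorem~\ref{thmx:A}, the integral points of $X$ are never Zariski dense.
\end{example}

\subsection{Proofs of Theorem~\ref{thmx:A} and Theorem~\ref{thmx:B}}
Theorem~\ref{thmx:D} supplies exactly the hypothesis that is missing in this example.

\begin{prop}\label{prop:vertical}
If $X$ has potentially dense integral points, then $X\to G$ is dominant and $R$ contains no non-zero vertical divisor with rational coefficients.
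\end{prop}

\begin{proof}
By Theorem~\ref{thm:Vojta}, the closure of the image of $X$ in $G$ is a translate of a semi-abelian subvariety. By the universal property of $G$, it is all of $G$.

Let $\Theta\in R$ be a non-zero vertical divisor with rational coefficients.
Since $a^*$ is an injective morphism of Hodge structures, the class of $\Theta$ is the pullback of a rational $(1,1)$-class on $A$.
Moreover, $a^*\colon\operatorname{Pic}^0(A)\to\operatorname{Pic}^0(\overline{X})$ is an isomorphism.
After replacing $\Theta$ by a multiple, we therefore have $\cO(\Theta)\cong a^*L$ for a line bundle $L$ on $A$, defined over $\Qb$.
Let $u$ be a rational section of $a^*L$ with divisor $\Theta$.

Let $\overline{X}\to Y\xrightarrow{\pi}A$ be the Stein factorization of $a$.
As $\Theta$ is vertical, $u$ has no zeros or poles on the generic fiber of $a$. So $u$ is the pullback of a rational section of $\pi^*L$, whose divisor is non-zero because its pullback is $\Theta$.

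On the other hand, $u$ trivializes $a^*L$ on $X$. For suitable $K$ and $S$, this trivialization extends to a model of $X$ over $\cO_{K,S}$ with a dense set of integral points.
These points $x$ satisfy $\|u(x)\|_v=1$ for all $v\notin S$.
Their images are dense in $Y$, which contradicts Theorem~\ref{thmx:D}.
\end{proof}

\begin{theorem}[= Theorem~\ref{thmx:B}]
The Malcev Lie algebras of smooth quasi-projective $\Qb$-varieties with potentially dense integral points are exactly those of $\Gm^k$-torsors over abelian $\Qb$-varieties.
\end{theorem}

\begin{proof}
Let $X$ have potentially dense integral points.
By Propositions~\ref{prop:criterion} and~\ref{prop:vertical} and Theorem~\ref{thm:Morgan}, its Malcev Lie algebra has Chevalley--Eilenberg algebra $\cC$.
Choose a basis of $R$ whose classes are the first Chern classes of line bundles $L_1,\dots,L_k$ on $A$.
The associated $\Gm^k$-torsor retracts onto a principal $(S^1)^k$-bundle over $A^{\an}$ with these Chern classes. This is a nilmanifold with minimal model $\cC$.

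Conversely, consider a $\Gm^k$-torsor over an abelian variety $A$.
Choose $K$ such that $A(K)$ is dense. Then choose $S$ such that the torsor extends over an abelian scheme model of $A$, and such that $\cO_{K,S}$ is a principal ideal domain with infinite unit group.
Every point of $A(K)$ lifts to an integral point of the torsor, and the lifts are dense in the fiber.
\end{proof}

\begin{theorem}[= Theorem~\ref{thmx:A}]
Let $X$ be a normal $\Qb$-variety with potentially dense integral points.
Then, every torsion-free nilpotent quotient of $\pi_1(X^{\an})$ has class at most two.
\end{theorem}

\begin{proof}
Choose a proper birational morphism $X'\to X$ with $X'$ smooth and quasi-projective.
Since $X$ is normal, the induced map on fundamental groups is surjective, so we may replace $X$ by $X'$.
A finitely generated torsion-free nilpotent group embeds in its unipotent completion.
For a quotient of $\pi_1(X^{\an})$, the Lie algebra of that completion is a quotient of the Malcev Lie algebra of $X$, which has class at most two by Theorem~\ref{thmx:B}.
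\end{proof}

\subsection{Proof of Corollary~\ref{corox:C}}
The following result is used only here. For compact K\"ahler manifolds it is due to Delzant \cite{Del}.

\begin{theorem}[\cite{Rog}]\label{thm:Rogov}
Let $X$ be a smooth quasi-projective $\C$-variety. If $\pi_1(X^{\an})$ has a solvable quotient which is not virtually nilpotent, then some finite \'etale cover of $X$ admits a fibration over a hyperbolic orbifold curve.
\end{theorem}

\begin{corollary}[= Corollary~\ref{corox:C}]
Let $X$ be a normal $\Qb$-variety with potentially dense integral points.
Then, every virtually solvable quotient $\Gamma$ of $\pi_1(X^{\an})$ has a subgroup of finite index which is nilpotent of class at most two.
\end{corollary}

\begin{proof}
As above, we may assume that $X$ is smooth and quasi-projective. After passing to a finite \'etale cover, we may assume that $\Gamma$ is solvable.

Suppose that $\Gamma$ is not virtually nilpotent.
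A hyperbolic orbifold curve has a finite \'etale cover which is a hyperbolic curve. So by Theorem~\ref{thm:Rogov}, some finite \'etale cover of $X$ dominates a hyperbolic curve over $\C$.
By spreading out and specializing, it dominates one over $\Qb$.
This cover has potentially dense integral points, which contradicts the theorems of Siegel and Faltings.

Hence $\Gamma$ has a torsion-free nilpotent subgroup of finite index.
This subgroup is a quotient of the fundamental group of a finite \'etale cover of $X$, and Theorem~\ref{thmx:A} applies to that cover.
\end{proof}

\end{document}
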